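\documentclass{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\io}{\int_\Omega}
\newcommand{\Ombar}{\overline\Omega}
\newcommand{\calF}{\mathcal F}
\newcommand{\calD}{\mathcal D}
\newcommand{\calC}{\mathcal C}
\newcommand{\calI}{\mathcal I}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calB}{\mathcal B}
\newcommand{\init}{^{(0)}}
\newcommand{\Tmax}{T_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dtt}{\,\frac{dt}{t}}
\newcommand{\drr}{\,\frac{dr}{r}}
\newcommand{\hw}{\hat w}
\newcommand{\Sph}{|\mathbb S^{n-1}|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\title{Finite-time blow-up without symmetry in the fully parabolic
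attraction-dominated attraction-repulsion chemotaxis system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Neumann problem for
\[
\begin{cases}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v_1)+\xi\nabla\cdot(u\nabla v_2)\\
\partial_tv_1=\Delta v_1-\beta v_1+\alpha u\\
\partial_tv_2=\Delta v_2-\delta v_2+\gamma u
\end{cases}
\]
with $\chi\alpha-\xi\gamma>0$ in an arbitrary smoothly bounded domain $\Omega\subset\R^n$.
For every $n\ge3$ we prove that the initial data leading to finite-time blow-up are dense.
For $n=2$ we obtain finite-time blow-up at every mass above the critical value
$4\pi/(\chi\alpha-\xi\gamma)$. No symmetry is assumed, and both results also apply to the
classical fully parabolic Keller--Segel system.

\medskip\noindent
\textbf{Math Subject Classification (MSC2020):} 35B44, 92C17; 35Q92, 35K55
\end{abstract}

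\section{Introduction}

Cells that follow a signal of their own making are commonly described by the Keller--Segel
system (\cite{KS,BBTW})
\begin{equation}\label{KS}
u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad v_t=\Delta v-v+u .
\end{equation}
Its finite-time singularities are well studied among radial solutions. In balls of dimension
$n\ge3$ they arise from a dense set of radial data (\cite{Win}; see \cite{LZ} for a recent
refinement of the energy criterion), and in discs they occur at every mass above $8\pi$
(\cite{HV,MW,MLL}). Much less is known without symmetry. In planar domains, masses below $4\pi$
give bounded solutions \cite{NSY}. The unbounded solutions with larger mass found in \cite{HW}
may blow up in finite or in infinite time. We are not aware of a result on finite-time blow-up
for \eqref{KS} in general bounded domains.

Adding a repellent leads to
\begin{equation}\label{AR}
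\begin{cases}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v_1)+\xi\nabla\cdot(u\nabla v_2)&\text{in }\Omega\times(0,T),\\
\partial_tv_1=\Delta v_1-\beta v_1+\alpha u&\text{in }\Omega\times(0,T),\\
\partial_tv_2=\Delta v_2-\delta v_2+\gamma u&\text{in }\Omega\times(0,T),\\
\partial_\nu u=\partial_\nu v_1=\partial_\nu v_2=0&\text{on }\partial\Omega\times(0,T),\\
(u,v_1,v_2)(\cdot,0)=(u\init,v_1\init,v_2\init)&\text{in }\Omega,
\end{cases}
\end{equation}
a model for the aggregation of microglia \cite{Luca}. If the signal equations are elliptic, the
sign of $\chi\alpha-\xi\gamma$ decides whether blow-up is possible (see \cite{TW}). For
\eqref{AR} itself with $\chi\alpha-\xi\gamma>0$, radial blow-up in balls of dimension $n\ge3$
is known if $\beta=\delta$, where the problem reduces to \eqref{KS} (\cite{FS,CY}). Lankeit
\cite{Lan} removed the condition $\beta=\delta$ for radial solutions in three-dimensional balls.
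The case $n\ge4$ is posed as an open problem in \cite{CY}.

We remove the restrictions on the dimension, on the domain and on the symmetry. Throughout,
$\Omega\subset\R^n$ is a bounded domain with smooth boundary, and
$\alpha,\beta,\gamma,\delta,\chi,\xi>0$ satisfy $\chi\alpha-\xi\gamma>0$.

\begin{theorem}\label{thm}
Let $n\ge3$. Let $u\init\in C(\Ombar)$ and $v_1\init,v_2\init\in W^{1,\infty}(\Omega)$ be
nonnegative, with $\io u\init=m_u>0$. For each $p\in(1,\frac{2n}{n+2})$ there are nonnegative
$u^{(k)}\in C(\Ombar)$ and $v_1^{(k)}\in W^{1,\infty}(\Omega)$, $k\in\mathbb N$, with
$\io u^{(k)}=m_u$ and
\[
u^{(k)}\to u\init\ \text{ in }L^p(\Omega),\qquad v_1^{(k)}\to v_1\init\ \text{ in }W^{1,2}(\Omega),
\]
such that the solution of \eqref{AR} with initial data $(u^{(k)},v_1^{(k)},v_2\init)$ blows up
at a finite time $T_k$. Moreover, $T_k\to0$.
\end{theorem}

\begin{theorem}\label{thm2}
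Let $n=2$. For every $m_u>\frac{4\pi}{\chi\alpha-\xi\gamma}$ and every $T>0$ there are
nonnegative $u\init\in C(\Ombar)$ and $v_1\init,v_2\init\in W^{1,\infty}(\Omega)$ with
$\io u\init=m_u$ such that the solution of \eqref{AR} blows up no later than at time $T$.
\end{theorem}

Theorem~\ref{thm} contains \cite[Theorem~1.1]{Lan}, since in a ball our approximations can be
chosen so as to preserve radial symmetry. The range of $p$ is the same as there, and we do not
claim that it is optimal. The constant in Theorem~\ref{thm2} cannot be lowered: for smaller
masses the argument of \cite{NSY} gives global existence (see \cite{FS}). Both theorems follow
from an energy criterion, Lemma~\ref{lem:bu}.

As in \cite{Lan}, we put
\begin{gather*}
w=(\chi\alpha-\xi\gamma)u,\qquad z=\chi v_1-\xi v_2,\qquad v=v_1,\\
a=\delta,\qquad b=(\delta-\beta)\chi,\qquad c=\beta,\qquad d=\frac{\alpha}{\chi\alpha-\xi\gamma},
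\end{gather*}
and arrive at the equivalent Neumann problem for
\begin{equation}\label{sys}
w_t=\Delta w-\nabla\cdot(w\nabla z),\qquad z_t=\Delta z-az+bv+w,\qquad v_t=\Delta v-cv+dw .
\end{equation}
If $\beta=\delta=1$, then $(w,z)$ solves \eqref{KS}, so our results cover that system too. With
\begin{align*}
\calF(w,z)&=\io w\ln w-\io wz+\frac12\io\big(|\nabla z|^2+az^2\big),\\
\calD(w,z)&=\io w|\nabla(\ln w-z)|^2+\io(\Delta z-az+w)^2
\end{align*}
one has, again as in \cite{Lan},
\begin{equation}\label{energy}
\frac{d}{dt}\calF=-\calD-b\io v(\Delta z-az+w)\le-\frac12\calD+\frac{b^2}2\io v^2 .
\end{equation}
Following Winkler \cite{Win}, we want to bound $-\calF$ by a sublinear power of $\calD$.

In \cite{Win,Lan} radial symmetry confines all concentration to the origin, and
$\io|\nabla z|^2$ itself is sublinear in $\calD$. This cannot be expected in general. The cells
may gather along a set of codimension two with the density $8\pi$ of the planar steady states,
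which makes $\io|\nabla z|^2$ large at moderate cost in $\calD$. For such configurations,
however, the entropy cancels the interaction energy to leading order. Our main task is to prove
this cancellation, with the exact constant and a power-type remainder, for arbitrary $w$
(Lemma~\ref{lem:key}). To this end we write the attraction as the divergence of a positive
semidefinite tensor and study this tensor along the heat flow.

That estimate is useful as long as only little mass is concentrated.
Section~\ref{sec:S} turns it into a bound for $\calF$ on a suitable set $S$, and
Section~\ref{sec:remain} shows that solutions stay in $S$ for a time which does not depend on
their energy. Section~\ref{sec:v} controls the last term in \eqref{energy} in every dimension.
The differential inequality, the initial data and the proofs of the theorems follow in
Sections~\ref{sec:ode}--\ref{sec:proof}. The two functional inequalities are proved in the
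appendices, where we also name the origin of the tools used.

We write $\|\cdot\|_q$ for $L^q$ norms. Constants may depend on $\Omega$, on the parameters
and on the mass $m=\int_\Omega w$.

\section{Local solutions}

We consider data
\begin{equation}\label{init}
0\le w\init\in C(\Ombar),\qquad \io w\init=m>0,\qquad z\init,v\init\in W^{1,\infty}(\Omega).
\end{equation}

\begin{lemma}\label{lem:ex}
There are $\Tmax\in(0,\infty]$ and a unique classical solution of \eqref{sys} with
$w\in C(\Ombar\times[0,\Tmax))$ and $z,v\in C([0,\Tmax);W^{1,q}(\Omega))$ for all $q<\infty$,
such that $\limsup_{t\nearrow\Tmax}\|w(t)\|_\infty=\infty$ if $\Tmax<\infty$. For
$t\in(0,\Tmax)$ we have $w>0$ in $\Ombar$, $\io w=m$ and
\begin{equation}\label{L1}
\|z(t)\|_1+\|v(t)\|_1\le C\big(m+\|z\init\|_1+\|v\init\|_1\big).
\end{equation}
\end{lemma}

\begin{proof}
The local theory is standard, see \cite[Lemma~3.1]{TW} and \cite[Lemma~3.1]{BBTW}. For
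\eqref{L1}, apply the $L^1$-contractivity of the heat semigroup first to $v$ and then to $z$.
\end{proof}

\section{Bounding \texorpdfstring{$\calF$}{F} by \texorpdfstring{$\calD$}{D} when little mass
is concentrated}\label{sec:S}

For $K>0$ we measure the concentrated part of $w$ by
\[
\calC_K(w)=\io\frac{w^2}{K+w}\ \ge\ \max\Big\{\io(w-K)_+,\ \frac12\int_{\{w>K\}}w\Big\},
\]
and we let
\[
S(m,\mu,K)=\Big\{(w,z)\in C^1(\Ombar)\times C^2(\Ombar)\ \Big|\ w>0,\ \io w=m,\
\calC_K(w)\le\mu,\ \partial_\nu z=0\Big\}.
\]
Given a positive $w\in C^1(\Ombar)$, let $V$ solve $-\Delta V+aV=w$, $\partial_\nu V=0$, and put
\[
E=\io wV=\io(|\nabla V|^2+aV^2),\qquad H=\io w\ln_+w,\qquad J=\nabla w-w\nabla V,
\]
\[
\Lambda=2+E+H+\|J\|_1,\qquad \kappa=\frac1{8n^2}.
\]

\begin{lemma}\label{lem:key}
Let $n\ge3$ and $m>0$. For positive $w\in C^1(\Ombar)$ with $\io w=m$ the following holds.
\begin{enumerate}
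\item[(i)] $E\le2H+C\Lambda^{1-\kappa}$.
\item[(ii)] For every $\eps>0$ there is $\mu=\mu(\eps,m)>0$ such that, for every $K>0$,
$\calC_K(w)\le\mu$ implies $E\le H+\eps\Lambda+C(\eps,K)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:key2}
Let $n=2$ and $m,K>0$. Then $\calF\ge-C(K)\ln(2+\calD)$ on $S(m,5\pi,K)$.
\end{lemma}

The proofs are given in Appendices~\ref{appA} and \ref{appB}. To relate $V$ to $z$, put $h=z-V$.
Then $\Delta h-ah=\Delta z-az+w$, and therefore
\begin{equation}\label{h}
\|h\|_{W^{2,2}}\le C\sqrt\calD,\qquad J=w\nabla(\ln w-z)+w\nabla h,
\end{equation}
\begin{equation}\label{Fsplit}
\calF=\io w\ln w-\frac E2+\frac12\io(|\nabla h|^2+ah^2)\ \ge\ H-\frac E2-|\Omega| .
\end{equation}

\begin{lemma}\label{lem:F}
Let $m>0$, and let $q=2$ if $n\ge3$ and $q=\frac32$ if $n=2$. There is $\mu_*>0$, with
$\mu_*=5\pi$ if $n=2$, such that for every $K>0$ all $(w,z)\in S(m,\mu_*,K)$ with
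$\calF(w,z)\le0$ satisfy
\[
-\calF\le C(K)(1+\calD)^{1-\kappa}\qquad\text{and}\qquad\|z\|_{W^{1,q}}^2\le C(K)(1+\calD).
\]
\end{lemma}

\begin{proof}
For $n=2$ use Lemma~\ref{lem:key2}, \eqref{h} and $\|V\|_{W^{1,3/2}}\le C\|w\|_1$.

Let $n\ge3$. Testing the equation for $V$ by $|\nabla h|\in W^{1,2}(\Omega)$ gives
$\io w|\nabla h|\le C\sqrt{E\calD}$. Hence $\|J\|_1\le\sqrt{m\calD}+C\sqrt{E\calD}$. By
\eqref{Fsplit}, $H\le\frac E2+|\Omega|$, so that $\Lambda\le C_1(1+E+\calD)$ with $C_1$
independent of $K$. Let $\mu_*$ be given by Lemma~\ref{lem:key}(ii) for $\eps=1/(4C_1)$. Then
$E\le\frac E2+\frac14(E+\calD)+C(K)$. Thus $E$, $\Lambda$ and $\|z\|^2_{W^{1,2}}$ are at most
$C(K)(1+\calD)$. Now \eqref{Fsplit} and Lemma~\ref{lem:key}(i) give the bound for $-\calF$.
\end{proof}

\section{Keeping solutions in \texorpdfstring{$S$}{S}}\label{sec:remain}

The next proof uses the truncation estimate of \cite{BG} and a product of functions of both
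unknowns, a device familiar from generalized solution concepts (e.g.\ \cite{LW}).

\begin{lemma}\label{lem:remain}
For all $m,A,K,\eps>0$ there is $t_*\in(0,1]$ such that, whenever \eqref{init} holds and
$\|z\init\|_{W^{1,1}}+\|v\init\|_1\le A$,
\[
\calC_K(w(t))\le\calC_K(w\init)+\eps\qquad\text{for }0<t<\min\{t_*,\Tmax\}.
\]
\end{lemma}

\begin{proof}
For $s>0$ write $z=e^{(t+s)\Delta}z\init+\zeta$. The first summand has its gradient bounded in
$L^2(\Omega)$ by some $C_s$. Since $W^{1,1}(\Omega)$ embeds compactly into $L^1(\Omega)$, we have
$\|\zeta(0)\|_1\le o(s)$, where $o(s)\to0$ as $s\to0$ uniformly in the data. Moreover,
$\zeta_t=\Delta\zeta+f$ with $\|f\|_1\le C$ by \eqref{L1}. Testing by
$\max\{-1,\min\{\zeta,1\}\}$ yields
\begin{equation}\label{trunc}
\int_0^t\int_{\{|\zeta|<1\}}\big(|\nabla\zeta|^2+|\nabla z|^2\big)\le C\big(o(s)+(1+C_s^2)t\big).
\end{equation}
Let $\Phi(w)=\frac{Kw}{K+w}$. It is concave, and $\Phi$, $w\Phi'$, $w^2|\Phi''|$ and
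$\Phi'^2/|\Phi''|$ are bounded by $2K$. Let $\psi$ be the square of a function in
$C_c^\infty((-1,1))$, with $0\le\psi\le\psi(0)=1$. Then $\psi'^2\le C\psi$, and
\begin{align*}
\frac d{dt}\io\Phi(w)\psi(\zeta)
&=\io|\Phi''|\psi\,\big(|\nabla w|^2-w\nabla w\cdot\nabla z\big)-2\io\Phi'\psi'\,\nabla w\cdot\nabla\zeta\\
&\qquad+\io w\Phi'\psi'\,\nabla\zeta\cdot\nabla z-\io\Phi\psi''|\nabla\zeta|^2+\io\Phi\psi'f\\
&\ge-CK\Big(1+\int_{\{|\zeta|<1\}}\big(|\nabla\zeta|^2+|\nabla z|^2\big)\Big)
\end{align*}
by Young's inequality. With \eqref{trunc} and $0\le1-\psi(\zeta)\le C|\zeta|$ we obtain
\[
\io\Phi(w(t))\ge\io\Phi(w\init)-CK\big(o(s)+(1+C_s^2)t\big).
\]
As $\calC_K(w)=m-\io\Phi(w)$, it remains to choose first $s$ and then $t_*$ small.
\end{proof}

\section{A space-time bound for \texorpdfstring{$v$}{v}}\label{sec:v}

The dimension is restricted in \cite{Lan} because $\|v\|_2$ is estimated by $\|w\|_1$. We compare
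$v$ with $z$ instead.

\begin{lemma}\label{lem:v}
For $0<t<\min\{1,\Tmax\}$,
\[
\int_0^t\|v\|_2^2\le C\Big(\|v\init\|_2^2+\|z\init\|_2^2+\int_0^t\|z\|_2^2\Big).
\]
\end{lemma}

\begin{proof}
The function $\tilde v=v-dz$ solves
$\tilde v_t=\Delta\tilde v-(c+bd)\tilde v+d(a-c-bd)z$, in which $w$ does not appear. Test by
$\tilde v$ and apply Gronwall's lemma.
\end{proof}

\section{A superlinear differential inequality}\label{sec:ode}

\begin{lemma}\label{lem:bu}
Let $n\ge2$, $m,A,K,T>0$ and $0<\mu<\mu_*$, with $\mu_*$ from Lemma~\ref{lem:F}. There is
$C_0>0$ such that all data satisfying \eqref{init},
\[
\calC_K(w\init)\le\mu,\qquad\|z\init\|_{W^{1,1}}+\|z\init\|_2+\|v\init\|_2\le A,\qquad
\calF(w\init,z\init)\le-C_0
\]
lead to $\Tmax\le T$.
\end{lemma}

\begin{proof}
Decreasing $T$, we may assume by Lemma~\ref{lem:remain} that $T\le1$ and
$(w,z)(t)\in S(m,\mu_*,K)$ for $0<t\le T$, $t<\Tmax$. Suppose that $\Tmax>T$. As long as
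$\calF\le0$, Lemma~\ref{lem:F}, Ehrling's lemma and \eqref{L1} give
$\|z\|_2^2\le\eps\calD+C_\eps$ for every $\eps>0$. With small $\eps$, \eqref{energy} and
Lemma~\ref{lem:v} then show that
\[
-\calF(w(t),z(t))\ \ge\ y(t):=C_0-C_1+\frac14\int_0^t\calD ,
\]
where $C_1$ does not depend on $C_0$. If $C_0>C_1$, the condition $\calF\le0$ therefore persists
on $[0,T]$, and Lemma~\ref{lem:F} gives $y\le C_2(1+4y')^{1-\kappa}$. For $C_0\ge C_1+2C_2$ this
implies
\[
y'\ge\frac18\Big(\frac y{C_2}\Big)^{\frac1{1-\kappa}}\qquad\text{in }(0,T).
\]
Since $y(0)=C_0-C_1$, this is impossible if $C_0$ is large.
\end{proof}

\section{Initial data with low energy}\label{sec:data}

Concentrating data of the following kind are familiar from \cite{Win,HW}.

\begin{lemma}\label{lem:data}
Let $n\ge3$, $p\in(1,\frac{2n}{n+2})$, and let $w\init,z\init$ be as in \eqref{init}. There are
$0\le w_\eps\in C(\Ombar)$ and $0\le\varphi_\eps\in C_c^\infty(\Omega)$ with $\io w_\eps=m$ such
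that, as $\eps\to0$, we have $w_\eps\to w\init$ in $L^p(\Omega)$, $\varphi_\eps\to0$ in
$W^{1,2}(\Omega)$ and $\calF(w_\eps,z\init+\varphi_\eps)\to-\infty$.
\end{lemma}

\begin{proof}
Fix $x_0\in\Omega$, a radial $0\le\varphi\in C_c^\infty(B_1)$ with integral $1$, and exponents
with $n(1-\frac1p)<r<s<\frac{n-2}2$. For small $\eps$ put
\[
w_\eps=(1-\eps^r)w\init+m\eps^{r-n}\varphi\Big(\frac{\cdot-x_0}\eps\Big),\qquad
\varphi_\eps=\eps^{-s}\varphi\Big(\frac{\cdot-x_0}\eps\Big).
\]
Both convergences follow by scaling. All terms of $\calF$ remain bounded, except for
$-\io w_\eps\varphi_\eps\le-m\eps^{r-s}\|\varphi\|_2^2$.
\end{proof}

\begin{lemma}\label{lem:data2}
Let $n=2$ and $m>4\pi$. There are $A,K>0$, $\mu<5\pi$ and positive $w_\eps\in C^1(\Ombar)$ of
mass $m$ whose potentials $V_\eps$ satisfy $\|V_\eps\|_{W^{1,1}}+\|V_\eps\|_2\le A$, and for which
$\calC_K(w_\eps)\le\mu$ and $\calF(w_\eps,V_\eps)\to-\infty$ as $\eps\to0$.
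\end{lemma}

\begin{proof}
Fix $x_0\in\partial\Omega$ and $4\pi<m_0<\min\{m,5\pi\}$. Let
$w_\eps=\frac{m-m_0}{|\Omega|}+m_0\varphi_\eps$, where $\varphi_\eps$ is smooth and supported in
$B_\eps(x_0)$, $0\le\varphi_\eps\le C\eps^{-2}$ and $\io\varphi_\eps=1$. Then
$\calC_K(w_\eps)\le m_0+C/K$, and $V_\eps$ is bounded in $W^{1,3/2}(\Omega)$. By the expansion of
the Neumann function (see \eqref{green2}), $V_\eps\ge\frac{m_0}\pi\ln\frac1\eps-C$ in
$\Omega\cap B_\eps(x_0)$. Hence \eqref{Fsplit} gives
$\calF(w_\eps,V_\eps)\le m_0\big(2-\frac{m_0}{2\pi}\big)\ln\frac1\eps+C$.
\end{proof}

\section{Proofs of Theorems~\ref{thm} and \ref{thm2}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Transform the data, apply Lemma~\ref{lem:data} along a sequence $\eps_k\to0$, and set
$u^{(k)}=w_{\eps_k}/(\chi\alpha-\xi\gamma)$ and $v_1^{(k)}=v_1\init+\varphi_{\eps_k}/\chi$. Since
$\calC_K(w)\le K^{1-p}\|w\|_p^p$, there is $K$ with $\calC_K(w_{\eps_k})\le\mu_*/2$ for all $k$.
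The transformed signals are bounded in $W^{1,2}(\Omega)$ and the energies tend to $-\infty$. For
each $T>0$, Lemma~\ref{lem:bu} therefore applies to all large $k$. We discard finitely many
terms of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Apply Lemma~\ref{lem:data2} with $m=(\chi\alpha-\xi\gamma)m_u$. For small $\eps$,
Lemma~\ref{lem:bu} applies to $u\init=w_\eps/(\chi\alpha-\xi\gamma)$, $v_1\init=V_\eps/\chi$ and
$v_2\init=0$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:key}}\label{appA}

Here $n\ge3$, and $\lesssim$ denotes an inequality up to a constant depending only on $\Omega$,
$a$ and $m$. The physical time no longer appears. We write
$\Gamma_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$, also with a distance in place of $x$, and
$\Gamma=\int_0^\infty\Gamma_t\,dt$ for the Newton kernel. For functions on $\R^n$, $f_t$ means
$\Gamma_t*f$. We use $f(F)$ as shorthand for $\int_Ff$.

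\subsection{Reflection and the stress identity}\label{ss:double}

Glue two copies of $\Ombar$ along $\partial\Omega$, with the signed distance to $\partial\Omega$
as transversal coordinate. This gives a closed manifold $M$ with a Lipschitz Riemannian metric
$\mathsf g$. We extend $w$ and $V$ evenly. Then $w$ is Lipschitz, and since $\partial_\nu V=0$, we
have $V\in W^{2,\infty}(M)$ and $-\Delta_{\mathsf g}V+aV=w$. From now on $m$, $E$, $H$ and
$\|J\|_1$ are integrals over $M$. This doubles all of them and does not affect the claims.

Let $B(y,r)$ be the geodesic balls, let $I_sf(y)=\int_M\dist(x,y)^{-s}f(x)\,dx$, and put
\[
\sigma=1+w+w\ln_+w+wV+V^2+|\nabla V|^2+|J|,\qquad\calI=I_{n-3}\sigma .
\]
Then $\sigma(M)\lesssim\Lambda\lesssim\calI$. The standard lower bound for the Neumann function
gives
\begin{equation}\label{green}
I_{n-2}w\lesssim V .
\end{equation}

From a finite atlas and affine maps we obtain a small $r_0>0$ and, measurably in $y\in M$, charts
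onto $B_{2r_0}\subset\R^n$ with $y\mapsto0$, $\mathsf g(0)=I$ and $|\nabla\mathsf g|\lesssim1$.
Within $B_r$, distances and volumes agree with the Euclidean ones up to factors $1+O(r)$. In such
a chart let $\hw=\sqrt{\det\mathsf g}\,w$ and $\mathsf A=\sqrt{\det\mathsf g}\,\mathsf g^{-1}$.
Then
\begin{equation}\label{ell}
-\Div(\mathsf A\nabla V)=\hw-a\sqrt{\det\mathsf g}\,V,\qquad|\mathsf A-I|\lesssim|x| .
\end{equation}
The $j$th component of the divergence of
$\frac12(\mathsf A\nabla V\cdot\nabla V)I-\nabla V\otimes\mathsf A\nabla V$ equals
$\frac12(\partial_j\mathsf A)\nabla V\cdot\nabla V-\partial_jV\Div(\mathsf A\nabla V)$. With
$T(q)=\frac12|q|^2I-q\otimes q$ and $w\nabla V=\nabla w-J$ we get
\begin{equation}\label{stress}
\Div\big(T(\nabla V)-\hw I+R_0\big)=g_0,\qquad|R_0|\lesssim|x|\sigma,\quad|g_0|\lesssim\sigma .
\end{equation}
Fix $\zeta\in C_c^\infty(B_{2r_0};[0,1])$ with $\zeta=1$ in $B_{r_0}$. All terms in
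\eqref{stress} are bounded, so for $0<s\le n-2$ we may test by $\zeta x|x|^{-s}\in W^{1,1}$. This
gives
\begin{equation}\label{mono}
\int\zeta|x|^{-s}\Big(\frac{n-2-s}2|\nabla V|^2+s(\partial_rV)^2\Big)
\le(n-s)\int\zeta|x|^{-s}\hw+C\big(I_{s-1}\sigma(y)+\Lambda\big).
\end{equation}
This is the Pohozaev computation behind the monotonicity formulae for stationary solutions of
the Liouville equation (cf.\ \cite{DaLio}).

\subsection{Consequences of monotonicity}

First we discard the points at which $w$ concentrates in dimension less than $k:=n-\frac52$.

\begin{lemma}\label{lem:G}
For every $\lambda\ge1$ there is a closed set $G\subset M$ such that
$\int_{M\setminus G}wV\lesssim\Lambda/\lambda$ and, for all measurable $F\subset G$ and
$r\in(0,1]$,
\begin{equation}\label{wI}
\int_Fw\,\calI\lesssim\Lambda\big(\lambda^nr^{1/2}+r^{3-n}w(F)\big).
\end{equation}
In particular, $\int_Gw\,\calI\lesssim\lambda^n\Lambda$.
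\end{lemma}

\begin{proof}
Fix $y\in M$ and let $X=I_{k-1}\sigma(y)+\Lambda$ and $Y=\int\zeta|x|^{-k}|\nabla V|^2$. Since
$k+2<n$, testing \eqref{ell} by $\zeta|x|^{-k}$ gives
$\int\zeta|x|^{-k}\hw\lesssim\sqrt Y+X$. So \eqref{mono} with $s=k$ shows that $Y\lesssim X$. By
Hardy's inequality, $\int|x|^{-k-2}(\zeta V)^2\lesssim X$ as well. Testing \eqref{ell} by
$\zeta^2|x|^{-k}V$ now yields
\begin{equation}\label{Ik}
I_k(wV)(y)\lesssim I_{k-1}\sigma(y)+\Lambda .
\end{equation}
Let $O_1$ be the open set of those $y$ for which $\sigma(B(y,r))>\lambda\,(wV)(B(y,5r))$ for
some $r$. By Vitali's covering lemma, $(wV)(O_1)\lesssim\Lambda/\lambda$. For $y\notin O_1$ and
$\varrho\in(0,1)$, a dyadic decomposition of $B(y,\varrho)$ gives
\[
I_{k-1}\sigma(y)\lesssim\lambda\varrho\,I_k(wV)(y)+\varrho^{1-n}\Lambda .
\]
Taking for $\varrho$ a small multiple of $1/\lambda$, we infer from \eqref{Ik} that
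$(wV)(B(y,r))\lesssim\lambda^{n-1}\Lambda r^k$ for all $r>0$.

Let $O_2$ be the open set of those $y$ for which $w(B(y,r))>\lambda^nr^k$ for some $r$. Cover
$O_2\setminus O_1$ by balls $B(y_i,5r_i)$, where $y_i\notin O_1$ and the $B(y_i,r_i)$ are disjoint
balls of this kind. Then $\sum r_i^k\le m\lambda^{-n}$, and so
$(wV)(O_2\setminus O_1)\lesssim\Lambda/\lambda$.

Put $G=M\setminus(O_1\cup O_2)$. For $F\subset G$, every ball of radius $r$ carries
$w1_F$-mass at most $\lambda^n(2r)^k$. Hence
$I_{n-3}(w1_F)\lesssim\lambda^nr^{1/2}+r^{3-n}w(F)$ everywhere, and \eqref{wI} follows from
Fubini's theorem.
\end{proof}

Let $w^*$ be the centred Hardy--Littlewood maximal function of $w$, and define
\[
L=\ln_+w^*\ \ge\ \ln_+w,\qquad\theta(y,t)=t\int_M\Gamma_t(\dist(x,y))\,w(x)\,dx\ \lesssim\ te^{L(y)}.
\]
We have $wL\le w\ln_+w+w\ln\Lambda+w^*/\Lambda$, and $w^*(M)\lesssim1+H$ by the $L\log L$ maximal
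inequality. Thus
\begin{equation}\label{wL}
\int_MwL\le H+C\ln\Lambda .
\end{equation}

\begin{lemma}\label{lem:point}
At every point $y\in M$,
\[
\text{(a) }\Big|V-\int_0^1\theta\dtt\Big|\lesssim\sqrt\calI,\qquad
\text{(b) }\int_0^1\theta^2\dtt\lesssim V+\calI,\qquad
\text{(c) }V\le L+C\calI .
\]
\end{lemma}

\begin{proof}
In the chart at $y$, let $\bar V(r)$ be the mean of $V$ over $\partial B_r$, and let
$\vartheta(r)=\hw(B_r)/(\Sph r^{n-2})$. Integration of \eqref{ell} over $B_r$ gives
\begin{equation}\label{flux}
-r\bar V'(r)=\vartheta(r)+O(e(r)),\qquad
e(r)=r^{3-n}\int_{\partial B_r}|\nabla V|+r^{2-n}\int_{B_r}V .
\end{equation}
By the Cauchy--Schwarz inequality and the trace theorem,
\[
\int_0^{r_0}e\drr\lesssim\int_{B_{r_0}}|x|^{2-n}(|\nabla V|+V)\lesssim\sqrt\calI,\qquad
\int_0^{r_0}e^2\drr\lesssim\calI,\qquad\bar V(r_0)\lesssim\sqrt\calI .
\]
Therefore
\begin{equation}\label{Vtheta}
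V(y)=\int_0^{r_0}\vartheta\drr+O(\sqrt\calI)=\int\zeta\,\Gamma\hw+O(\sqrt\calI).
\end{equation}
The last integral differs from $\int_0^1\theta\dtt$ by $O(I_{n-3}w(y))$. By \eqref{flux},
$I_{n-3}w(y)\lesssim1+\int_0^{r_0}\vartheta\,dr\lesssim\sqrt\calI$. This proves (a).

Next, \eqref{mono} with $s=n-2$ and \eqref{Vtheta} show that
\begin{equation}\label{radial}
\int_0^{r_0}(r\bar V')^2\drr\le2V(y)+C\calI .
\end{equation}
Hence $\int_0^{r_0}\vartheta^2\drr\lesssim V+\calI$. Since
$\theta(y,t)\lesssim t+\int_0^{r_0}\vartheta(r)(r/\sqrt t)^ne^{-r^2/8t}\drr$, Young's convolution
inequality on the multiplicative group gives (b).

Finally let $r_1=r_0e^{-L(y)/2}$. As $\vartheta(r)\lesssim r^2e^{L(y)}$, \eqref{flux} gives
$V(y)-\bar V(r_1)\lesssim\sqrt\calI$. Using $|\tau|\le\frac14\tau^2+1$ and \eqref{radial}, we find
\[
\bar V(r_1)-\bar V(r_0)\le\frac14\big(2V(y)+C\calI\big)+\frac12L(y).
\]
Adding these estimates yields (c).
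\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}(ii)]
Split $M$ into $M\setminus G$, $G\cap\{w\le K\}$ and $F=G\cap\{w>K\}$, and note that
$w(F)\le4\mu$ and $\int_MV=m/a$. By Lemma~\ref{lem:G}, Lemma~\ref{lem:point}(c) and \eqref{wL},
\[
E\le H+C\ln\Lambda+CK+C\Lambda\big(\lambda^{-1}+\lambda^nr^{1/2}+r^{3-n}\mu\big).
\]
Choose first $\lambda$ large, then $r$ small, and then $\mu$ small.
\end{proof}

\subsection{A rank estimate along the heat flow}

A divergence-free matrix-valued measure of rank at least $n-1$ cannot live on a set of dimension
$n-2$; see \cite{AS,ADHR} for results of this type. We need a quantitative form which bounds the
number of exceptional scales. Its proof starts from the principle that concave homogeneous
functions of caloric functions are supercaloric (cf.\ \cite{BB}).

\begin{lemma}\label{lem:rank}
Let $U\ge0$ be bounded and compactly supported in $\R^n$ with $0<\|U\|_1\le m$. Let $P\in L^1$ be
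a symmetric matrix field with $P\ge UI$ and
\[
\Div(P-2UI)=g+\Div R,\qquad g,R\in L^1 .
\]
Let $\eta\in(0,1)$, $\ell,N\ge1$ and $e^{-N}\le t_1<t_0\le e^{-\ell-2}$. Let $\calB$ be the set of
$(x,t)\in\R^n\times(t_1,t_0)$ at which $e^{-\ell}\le tU_t\le e^\ell$ and the second smallest
eigenvalue of $P_t$ exceeds $(2+\eta)U_t$. Then, with $\calE=\int(\tr P+U\ln(1+U))$,
\[
\iint_\calB U_t\,dx\dtt\lesssim\eta^{-2}\Big(\ell\,\|U\|_1^{1/8}\calE^{7/8}
+\sqrt{Nt_0}\,\|g\|_1+N^{3/2}\|R\|_1\Big).
\]
\end{lemma}

\begin{proof}
Double integrals are taken over $\R^n\times(t_1,t_0)$ with respect to $dx\,dt$. Put
\[
Q=\frac{P_t}{U_t}\ge I,\qquad q=\ln(tU_t),\qquad p=\nabla q,\qquad
\omega^2=\sum_j\big|Q^{-1/2}(\partial_jQ)Q^{-1/2}\big|^2,
\]
with the Frobenius norm, and let $\mathcal L=\partial_t-\Delta-2p\cdot\nabla$. Then
$(\partial_t-\Delta)(U_t\Phi)=U_t\mathcal L\Phi$ for smooth $\Phi$, and
\begin{equation}\label{calc}
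\mathcal LQ=0,\qquad\mathcal Lq=\frac1t-|p|^2,\qquad D^2q\ge-\frac I{2t},\qquad
t|p|^2\le\ln\frac{\|U\|_1}{(4\pi t)^{n/2}U_t}.
\end{equation}
For the two inequalities, consider the probability density proportional to
$U(y)\Gamma_t(x-y)$. Its covariance matrix is $4t^2D^2q+2tI$. The mean of $y-x$ is $2tp$, and
Jensen's inequality applies to $e^{|y-x|^2/4t}$. With $f=g_t+\Div R_t$, the equation becomes
\begin{equation}\label{Qeq}
(Q-2I)p=\frac f{U_t}-\Div Q .
\end{equation}

\emph{Step 1: $Q$ varies slowly.} Let $\varphi(Q)=(\tr Q)^{1/2}(\det Q)^{1/4n}$, so that
$(\tr Q)^{1/2}\le\varphi\le(\tr Q)^{3/4}$. For symmetric $X$ put $x_1=\tr X/\tr Q$ and
$\tilde X=Q^{-1/2}XQ^{-1/2}$. Since $(\tr\tilde X)^2\le n|\tilde X|^2$,
\[
\frac{D^2\varphi[X,X]}\varphi=\Big(\frac{x_1}2+\frac{\tr\tilde X}{4n}\Big)^2-\frac{x_1^2}2
-\frac{|\tilde X|^2}{4n}\le-\frac{|\tilde X|^2}{8n}.
\]
Thus $(\partial_t-\Delta)(U_t\varphi(Q))\ge\frac1{8n}U_t\sqrt{\tr Q}\,\omega^2$, and by H\"older's
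inequality $\iint U_t\sqrt{\tr Q}\,\omega^2\le8n\|U\|_1^{1/4}\calE^{3/4}$. Differentiating
$\int((1+U_t)\ln(1+U_t)-U_t)$ in $t$ gives $\iint_{\{U_t\ge1\}}U_t|p|^2\le2\calE$. As
$\|U\|_1\le\calE$, it follows that
\begin{equation}\label{Xi}
\Xi:=\iint_{\{U_t\ge1\}}U_t\big(\sqrt{\tr Q}\,\omega^2+\omega|p|\big)\lesssim\|U\|_1^{1/8}\calE^{7/8}.
\end{equation}
Moreover, \eqref{calc} and $\|f\|_1\lesssim\|g\|_1+t^{-1/2}\|R\|_1$ give
\begin{equation}\label{Xi2}
\Xi':=\iint_{\{U_t\ge1\}}|p||f|\lesssim\sqrt{Nt_0}\,\|g\|_1+N^{3/2}\|R\|_1 .
\end{equation}

\emph{Step 2: $p$ is nearly annihilated by $Z:=I-2Q^{-1}$.} Take a smooth
$\Psi_1\colon\R\to[0,1]$ which equals $1$ on $[-\ell-1,\ell+1]$ and vanishes outside
$[-\ell-2,\ell+2]$. We claim that
\begin{equation}\label{Zp}
\iint U_t\Psi_1(q)|Zp|^2\lesssim\Xi+\Xi'.
\end{equation}
Let $\tilde U=\int_0^{U_t}\Psi_1(\ln(t\tau))\,d\tau$. Then $\nabla\tilde U=U_t\Psi_1(q)p$ and
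$0\le\tilde U\le U_t$. Both $\tilde U$ and $\Psi_1(q)$ vanish outside the bounded set
$\{U_t\ge1\}$. Put $Y=Q^{-1}Z$ and note that $Z$ and $Y$ have operator norm at most $1$. By
\eqref{Qeq}, with summation over repeated indices,
\[
\int U_t\Psi_1|Zp|^2=\int\Psi_1\,Yp\cdot f-\int\partial_i\tilde U\,Y_{ij}\,\partial_lQ_{jl}.
\]
We exchange the derivatives $\partial_i$ and $\partial_l$ by integrating by parts twice. The
second derivatives of $Q$ cancel, and
\begin{equation}\label{null}
\int\partial_i\tilde U\,Y_{ij}\partial_lQ_{jl}=\int\partial_l\tilde U\,Y_{ij}\partial_iQ_{jl}
-\int\tilde U\big(\partial_iY_{ij}\,\partial_lQ_{jl}-\partial_lY_{ij}\,\partial_iQ_{jl}\big).
\end{equation}
We have $|(\partial_iY)Q^{1/2}|\lesssim\omega$ and
$|Q^{-1/2}\partial_lQ|\le\sqrt{\tr Q}\,\omega$. So the last integrand is
$O(U_t\sqrt{\tr Q}\,\omega^2)$.

In the first term on the right of \eqref{null} we use $|Y(\partial_iQ)p|\le\omega|Q^{1/2}p|$. By
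\eqref{Qeq}, $Q^{1/2}p=Q^{-1/2}(2p-\Div Q+f/U_t)$, and trivially
$|Q^{1/2}p|\le\sqrt{\tr Q}\,|p|$. Hence
\[
\omega|Q^{1/2}p|\lesssim\omega|p|+\sqrt{\tr Q}\,\omega^2
+\omega\min\Big\{\frac{|f|}{U_t},\sqrt{\tr Q}\,|p|\Big\}
\lesssim\omega|p|+\sqrt{\tr Q}\,\omega^2+\frac{|p||f|}{U_t},
\]
where the minimum was bounded by the geometric mean. This proves \eqref{Zp}.

\emph{Step 3: counting scales.} Let $\eta_1=\frac\eta{6n}$ and
$\Theta=\eta_1^2(\eta_1^2I+Z^2)^{-1}$. Then
\[
0\le\Theta\le I,\qquad0\le I-\Theta\le\eta_1^{-2}Z^2 .
\]
On $\calB$, at least $n-1$ eigenvalues of $Z$ exceed $\eta/3$, so $\tr\Theta\le\frac54$ there. Let
$\psi=\psi_0(\tr\Theta)$, where $\psi_0$ is a fixed smooth function with values in $[0,1]$, equal
to $1$ on $[0,\frac54]$ and to $0$ on $[\frac32,\infty)$. From $\mathcal LQ=0$, $Q\ge I$ and
$\Theta=\operatorname{Re}\,\eta_1(\eta_1I+iZ)^{-1}$ we get
\[
|\nabla\Theta|+|\nabla\psi|\lesssim\eta^{-1}\omega,\qquad|\mathcal L\psi|\lesssim\eta^{-2}\omega^2 .
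\]
Choose a smooth $\Psi$ with $\Psi(-\infty)=0$, $0\le\Psi'\le1$ and $|\Psi''|\le2$, such that
$\Psi'=1$ on $[-\ell,\ell]$ and $\Psi'=0$ outside $[-\ell-1,\ell+1]$. Then $0\le\Psi\le4\ell$, and
by \eqref{calc}
\[
\mathcal L(\Psi(q)\psi)=\frac{\Psi'\psi}t-(\Psi'+\Psi'')\psi|p|^2-2\Psi'p\cdot\nabla\psi
+\Psi\,\mathcal L\psi .
\]
Multiplying by $U_t$ and integrating, we obtain
\[
\iint\frac{U_t\Psi'\psi}t\le\iint U_t(\Psi'+\Psi'')\psi|p|^2+4\ell\|U\|_1+C\eta^{-2}\ell\,\Xi .
\]
Write $|p|^2=p\cdot\Theta p+p\cdot(I-\Theta)p$. By \eqref{Zp}, the second summand contributes at
most $C\eta^{-2}(\Xi+\Xi')$. For the first we use $U_t(\Psi'+\Psi'')p=\nabla(U_t\Psi'(q))$,
the bound $D^2q\ge-I/2t$, and $\tr\Theta\le\frac32$ where $\psi\ne0$:
\[
\iint U_t(\Psi'+\Psi'')\psi\,p\cdot\Theta p=-\iint U_t\Psi'\Div(\psi\Theta p)
\le\frac34\iint\frac{U_t\Psi'\psi}t+C\eta^{-1}\Xi .
\]
The first term on the right can be absorbed. Since $\Psi'\psi=1$ on $\calB$, the lemma follows
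from \eqref{Xi} and \eqref{Xi2}.
\end{proof}

\subsection{The pair stress}

For bounded, compactly supported $f\ge0$ on $\R^n$ let
\[
\mathsf S[f](x)=\frac1{2\Sph}\int_{\R^n}\int_0^1f(x-\tau y)\,f(x+(1-\tau)y)\,
\frac{y\otimes y}{|y|^n}\,d\tau\,dy .
\]
This is the Irving--Kirkwood tensor \cite{IK}, whose positivity was exploited by Serre
\cite{Serre}. It is positive semidefinite, increasing in $f$, and supported in the convex hull of
the support of $f$. Testing by a vector field and symmetrizing in the two points shows that
\begin{equation}\label{divS}
\Div\mathsf S[f]=f\,\nabla(\Gamma*f),\qquad\int\tr\mathsf S[f]=\frac{n-2}2\int f\,\Gamma*f .
\end{equation}
The constant $2$ in Lemma~\ref{lem:key}(i) comes from the next estimate.

\begin{lemma}\label{lem:S}
For all $s,t>0$, the sum of the two smallest eigenvalues of $\mathsf S[f]_t(x)$ is at least
\[
s\iint f(y)f(y')\,\Gamma_s(y-y')\sqrt{\Gamma_t(x-y)\Gamma_t(x-y')}\,dy\,dy'.
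\]
\end{lemma}

\begin{proof}
By log-concavity and Jensen's inequality, the mean of $\Gamma_t(x-\cdot)$ over the segment
$[y,y']$ is at least $\sqrt{\Gamma_t(x-y)\Gamma_t(x-y')}$. Hence
$\mathsf S[f]_t(x)\ge\int\mathsf S[\tilde f]$, where $\tilde f=f\sqrt{\Gamma_t(x-\cdot)}$.

Let $\Pi$ be a two-dimensional subspace. The trace of $\int\mathsf S[\tilde f]$ over $\Pi$ is the
quadratic form in $\tilde f$ with the convolution kernel
\[
\frac{|y_\Pi|^2}{2\Sph|y|^n}=\int_0^\infty\frac{|y_\Pi|^2}{4\tau}\Gamma_\tau(y)\,d\tau
\ge\int_0^s\frac{|y_\Pi|^2}{4\tau}\Gamma_\tau(y)\,d\tau .
\]
Because $\dim\Pi=2$, we have
$\frac{|y_\Pi|^2}{4\tau}\Gamma_\tau=\partial_\tau(\tau\Gamma_\tau)-\tau\Delta_{\Pi^\perp}\Gamma_\tau$.
The kernel $-\Delta_{\Pi^\perp}\Gamma_\tau$ has a nonnegative Fourier transform. So the trace is
at least $s\int\tilde f\,\tilde f_s$. Now minimize over $\Pi$.
\end{proof}

\subsection{The intermediate scales}

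For part (i) we may assume that $\Lambda$ is as large as we wish. We fix
\[
\lambda=\Lambda^\kappa,\qquad\eta=\frac1\lambda,\qquad\ell=12\lambda,\qquad\rho=e^{-\ell},\qquad
s_0=\frac{\eta\rho^4}{1+\eta},
\]
and take $G$ from Lemma~\ref{lem:G}.

\begin{lemma}\label{lem:mid}
Let $\Lambda^2\le N\le\Lambda^2e^\lambda$ and $s_1=e^{-N}$. Then
\[
\int_{s_1}^{s_0}\iint_{G\times G}\Gamma_s(\dist(y,y'))\,w(y)w(y')\,dy\,dy'\,ds
\le(2+C\eta)\int_Mw\min\{L,N\}+\frac{C\Lambda}\lambda .
\]
\end{lemma}

\begin{proof}
Put $t_i=\frac{1+\eta}\eta s_i$. Then $e^{-N}\le t_1<t_0=\rho^4$, and $N\le e^{2\lambda}$. In the
first two steps we work in the chart at a fixed centre $y_0\in M$, and we write
\[
\Sigma=\sigma(B_{3\rho}),\qquad\Sigma'=\int_{G\cap B_\rho}w(V+\calI).
\]

\emph{Step 1: localization.} Let $F=\hw1_{B_{3\rho}}$ and $W=\Gamma*F$. By \eqref{green} and
\eqref{divS},
\[
\|\nabla W\|_2^2+\int\tr\mathsf S[F]+\rho^{2-n}\|F\|_1^2\lesssim\int FW\lesssim\Sigma .
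\]
Let $V_1\in W_0^{1,2}(B_{3\rho})$ solve
$-\Delta V_1=\Div((\mathsf A-I)\nabla V)-a\sqrt{\det\mathsf g}\,V$. Then
$\|\nabla V_1\|_2\lesssim\rho\sqrt\Sigma$. By \eqref{ell}, $V_2=V-W-V_1$ is harmonic in
$B_{3\rho}$, so $|\nabla V_2|\lesssim\rho^{-n/2}\sqrt\Sigma$ in $B_{2\rho}$. In $B_{2\rho}$ we
therefore have
\[
\Div T(\nabla W+\nabla V_2)=\Div\mathsf S[F]+F\nabla V_2,
\]
\[
\|F\nabla V_2\|_1\lesssim\frac\Sigma\rho,\qquad
\|T(\nabla V)-T(\nabla W+\nabla V_2)\|_1\lesssim\rho\Sigma .
\]
Take a cut-off function $0\le\zeta_\rho\le1$ which equals $1$ in $B_\rho$, is supported in
$B_{(1+\eta)\rho}$, and satisfies $|\nabla\zeta_\rho|\lesssim1/(\eta\rho)$. Put
\[
U=\zeta_\rho\hw,\qquad P=\zeta_\rho\big(\mathsf S[F]+\hw I\big).
\]
Together with \eqref{stress}, the above shows that Lemma~\ref{lem:rank} applies with
$\calE\lesssim\Sigma$, $\|g\|_1\lesssim\lambda\Sigma/\rho$ and $\|R\|_1\lesssim\rho\Sigma$. Let
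$\calB'$ be the union of $\calB$ and the part of $\R^n\times(t_1,t_0)$ where $tU_t>e^\ell$. On
this part $U_t/t\le e^{-\ell}U_t^2$, and
$\int_0^\infty\int U_t^2\,dx\,dt=\frac12\int U\,\Gamma*U\lesssim\Sigma$. By our choice of the
parameters,
\begin{equation}\label{X}
X:=\iint_{\calB'}U_t\,dx\dtt\lesssim\lambda^3\|U\|_1^{1/8}\Sigma^{7/8}+e^{-\lambda}\Sigma .
\end{equation}

\emph{Step 2: a local energy bound.} Let $f=\hw1_{G\cap B_\rho}\le U$. Since $B_\rho$ is convex,
$P-UI\ge\mathsf S[f]$. Let $e(x,t)$ be the lower bound in Lemma~\ref{lem:S} for $s=\eta t$, and
let $\phi(y,t)=sf_s(y)\lesssim\theta(y,2s)$. The inequality between the geometric and the
arithmetic mean gives
\begin{equation}\label{e}
e(x,t)\le\int\Gamma_t(x-y)f(y)\phi(y,t)\,dy .
\end{equation}
By \eqref{green} and Lemma~\ref{lem:point}(b),
\[
\int_{t_1}^{t_0}\int f\phi\,dy\dtt\lesssim\Sigma,\qquad
\int_{t_1}^{t_0}\int f\phi^2\,dy\dtt\lesssim\Sigma'.
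\]
We integrate $e$ with respect to $dx\,dt/t$ over three regions which cover
$\R^n\times(t_1,t_0)$.

On $\calB'$, \eqref{e} and the Cauchy--Schwarz inequality give the bound $C\sqrt{X\Sigma'}$.

Next let $tU_t(x)<e^{-\ell}$. The elementary inequality
$\Gamma_s(y-y')\le\eta^{-n/2}\,\Gamma_t(x-y')\,e^{|x-y|^2/4(t-s)}$ shows that
\[
\phi(y,t)^{1/4}\le\lambda^{n/8}e^{-\ell/4}e^{|x-y|^2/8t}.
\]
Insert this into \eqref{e} and use $\phi^{3/4}\le1+\phi$. This region then contributes at most
$C\lambda^{n/8}e^{-3\lambda}N\Sigma\lesssim\Sigma/\lambda$.

In the remaining region, $tU_t\ge e^{-\ell}$ and the two smallest eigenvalues of $P_t$ are at most
$(2+\eta)U_t$. Lemma~\ref{lem:S} thus gives $e\le(2+2\eta)U_t$. By Jensen's inequality,
\[
(1-\eta)\int_{\{tU_t\ge e^{-\ell}\}}U_t\le\int\Big(U_t-\frac{\eta e^{-\ell}}t\Big)_+
\le\int_{\{tU>\eta e^{-\ell}\}}U .
\]
Since $t_0e^\ell U/\eta\le w$, the set of $t\in(t_1,t_0)$ with $tU>\eta e^{-\ell}$ has
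$dt/t$-measure at most $\min\{\ln_+w,N\}$. Altogether,
\begin{equation}\label{local}
\int_{t_1}^{t_0}\int e\,dx\dtt\le(2+C\eta)\int U\min\{L,N\}+C\sqrt{X\Sigma'}+\frac{C\Sigma}\lambda .
\end{equation}
On the other hand, $\int\sqrt{\Gamma_t(x-y)\Gamma_t(x-y')}\,dx=e^{-|y-y'|^2/16t}$. Moreover,
$(1+\frac\eta4)|y-y'|^2\le(1+\eta)\dist(y,y')^2$ in $B_\rho$, because $\rho\le\eta^2$. The
substitution $s'=\eta t/(1+\eta)$ therefore shows that the left-hand side of \eqref{local} is at
least
\[
(1-C\eta)\int_{s_1}^{s_0}\iint_{(G\cap B_\rho)^2}\Gamma_{s'}(\dist(y,y'))\,\hw(y)\hw(y')\,dy\,dy'\,ds'.
\]

\emph{Step 3: averaging over the centre.} Let $\langle\cdot\rangle$ denote integration over
$y_0\in M$, divided by the Euclidean volume $|B_\rho|$. For each $y\in M$ we have
$\langle\zeta_\rho(y)\rangle\le1+C\eta$. If $\dist(y,y')\le\eta\rho$, then
$\langle1_{B_\rho}(y)1_{B_\rho}(y')\rangle\ge1-C\eta$. Pairs at larger distance contribute only
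$O(1)$ to the integral in the lemma, since $s_0\le\rho^4$.

Furthermore, $\langle\|U\|_1\rangle\lesssim1$ and $\langle\Sigma\rangle\lesssim\Lambda$, and
Lemma~\ref{lem:G} gives $\langle\Sigma'\rangle\lesssim\lambda^n\Lambda$. By \eqref{X} and
H\"older's inequality, $\langle X\rangle\lesssim\lambda^3\Lambda^{7/8}$. Hence
\[
\big\langle\sqrt{X\Sigma'}\big\rangle\lesssim\lambda^{\frac{n+3}2}\Lambda^{\frac{15}{16}}\le\frac\Lambda\lambda,
\]
because $\kappa(n+5)\le\frac18$. Averaging \eqref{local} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}(i)]
By \eqref{wL}, $\int_0^\infty w(\{L>N\})\,dN\lesssim\Lambda$. So we can choose
$N\in[\Lambda^2,\Lambda^2e^\lambda]$ such that
\begin{equation}\label{N}
N\,w(\{L>N\})\lesssim\frac\Lambda\lambda .
\end{equation}
Let $s_1=e^{-N}$. By Lemma~\ref{lem:G} and Lemma~\ref{lem:point}(a),
\[
E\le\int_Gw\int_0^1\theta\dtt+\frac{C\Lambda}\lambda+C\sqrt{\lambda^n\Lambda}.
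\]
We split the inner integral at $s_1$ and $s_0$.

For $(s_0,1)$, we use $\ln\frac1{s_0}\lesssim\lambda$. The Cauchy--Schwarz inequality and
Lemma~\ref{lem:point}(b) bound this part by $C\sqrt{\lambda^{n+1}\Lambda}\lesssim\Lambda/\lambda$.

For $(s_1,s_0)$, the pairs in $G\times(M\setminus G)$ contribute at most
$C\int_{M\setminus G}wV\lesssim\Lambda/\lambda$, by symmetry and \eqref{green}. The pairs in
$G\times G$ are covered by Lemma~\ref{lem:mid}.

For $(0,s_1)$, the inner integral is bounded by a constant where $L\le N$, since
$\theta\lesssim te^L$. On $F=G\cap\{L>N\}$ it is at most $L+C\calI$, by Lemma~\ref{lem:point}(a)
and (c). As $w(F)\lesssim1/\Lambda$, inequality \eqref{wI} with $r=\lambda^{-2n-2}$ gives
$\int_Fw\,\calI\lesssim\Lambda/\lambda$.

Collecting these estimates, we arrive at
\begin{align*}
E&\le(2+C\eta)\int_Mw\min\{L,N\}+\int_{\{L>N\}}wL+\frac{C\Lambda}\lambda\\
&\le(2+C\eta)\int_MwL+N\,w(\{L>N\})+\frac{C\Lambda}\lambda .
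\end{align*}
By \eqref{wL} and \eqref{N}, the right-hand side is at most $2H+C\Lambda^{1-\kappa}$.
\end{proof}

\section{Proof of Lemma~\ref{lem:key2}}\label{appB}

Now $n=2$, and constants may also depend on $K$. The integral of the mass in excess of $8\pi$
used below governs the radial theory of \cite{MW,MLL}. We combine it with the symmetrization used
for parabolic-elliptic systems (cf.\ \cite{Nagai}) and with the exponential estimate of \cite{BM}.

We again work on the double $M$, where $\int_M(w-K)_+\le10\pi$. By straightening the boundary
conformally and reflecting, we obtain for each $y\in M$ a chart onto a fixed disc $B_{r_0}$, with
$y\mapsto0$ and metric $e^{2\varphi}|dx|^2$, where $\|\varphi\|_{W^{1,\infty}}\lesssim1$. For
$\hw=e^{2\varphi}w$ we have
\[
-\Delta V=\hw-ae^{2\varphi}V,\qquad|\nabla\hw-\hw\nabla V|\lesssim|J|+w .
\]
Since $\|V\|_4\lesssim1$, elliptic regularity shows that
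\begin{equation}\label{C1}
V+\frac1{2\pi}\ln|\cdot|*(\hw1_{B_{r_0}})\quad\text{is bounded in }C^1(B_{r_0/2}).
\end{equation}
In particular,
\begin{equation}\label{green2}
V(y)=\frac1{2\pi}\int_0^1w(B(y,r))\drr+O(1)\qquad\text{for all }y\in M .
\end{equation}

\emph{Step 1: choice of a centre.} Fix $\eps_*\in(0,1)$ such that all balls of radius $\eps_*$
have area at most $\pi/K$. Let $\eps$ be the largest radius in $(0,\eps_*]$ for which all balls
have $w$-mass at most $6\pi$. If $\eps<\eps_*$, choose $x_0$ with $w(B(x_0,\eps))=6\pi$.
Otherwise let $x_0$ be arbitrary. Put
\[
R=\eps+\dist(\cdot,x_0),\qquad\mu(r)=w(B(x_0,r)),\qquad\calH=\int_Mw\ln_+(R^2w),
\]
\[
B_+=\int_0^1(\mu(r)-8\pi)_+\drr,\qquad B_-(s)=\int_{\min\{s,1\}}^1(8\pi-\mu(r))_+\drr .
\]
Let $c_0\le\frac1{16}$ be a positive constant with $4c_0(1+\operatorname{diam}M)\le\eps_*$. Then
\begin{equation}\label{six}
w\big(B(y,4c_0R(y))\big)\le6\pi\qquad\text{for all }y\in M .
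\end{equation}
Indeed, if $\eps=\eps_*$ or $\dist(y,x_0)\le3\eps$, the radius is at most $\eps$. Otherwise the
ball is disjoint from $B(x_0,\eps)$, and the two balls together have mass at most $12\pi$.

\emph{Step 2: the energy is bounded below in terms of $B_+$.} Let
$V_0(y)=\frac1{2\pi}\int_0^{c_0R(y)}w(B(y,r))\drr$. For $r\ge R(y)$ we have
$B(y,r)\subset B(x_0,2r)$. So \eqref{green2} gives
\begin{equation}\label{V2}
V\le V_0-4\ln R+\frac1{2\pi}\big(B_+-B_-(R)\big)+C .
\end{equation}
By \eqref{six}, Jensen's inequality and $\frac35\cdot\frac{6\pi}{2\pi}<2$, the integral of
$e^{3V_0/5}$ over $B(y,c_0R(y))$ is $O(R(y)^2)$. Every dyadic shell of $R$ is covered by a bounded
number of such balls. Therefore the function
$\omega=\frac12\min\{\ln\frac R\eps,\ln_+\frac1R\}$ satisfies
\[
\int_Me^{\frac35V_0-\omega}R^{-2}\lesssim1 .
\]
We use the inequalities $s\tau\le s\ln_+s+e^\tau$ and $s\ln_+\frac1s\le s\omega+e^{-\omega}$ with
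$s=R^2w$. They yield
\begin{equation}\label{young}
\frac35\int_MwV_0\le\calH+\int_Mw\omega+C,\qquad\int_Mw\ln(R^2w)\ge\calH-\int_Mw\omega-C .
\end{equation}
Let $r_*$ be the largest $r\in[\eps,1]$ with $\mu(r)\le8\pi$. Use the first entry of the minimum
defining $\omega$ inside $B(x_0,r_*)$ and the second one outside. Fubini's theorem gives
\[
2\int_Mw\omega\le B_-(\eps)+B_++C .
\]
Moreover, $\int_MwB_-(R)\ge6\pi B_-(\eps)-C$. This follows by integrating over $B(x_0,\eps)$ if
$\eps<\eps_*$, and it is trivial otherwise. Combining these bounds with \eqref{Fsplit},
\eqref{V2} and \eqref{young}, we find
\begin{equation}\label{F2}
2\calF\ge\frac\calH6-2\int_Mw\omega+\frac32B_-(\eps)-C(1+B_+)\ge\frac\calH6-C(1+B_+).
\end{equation}

\emph{Step 3: the bound for $B_+$.} In the chart at $x_0$, take
$\zeta\in C_c^\infty(B_{r_0/2};[0,1])$ with $\zeta=1$ in $B_{r_0/4}$. For $r<r_0/8$ put
$X=\zeta x\min\{1,r/|x|\}$. The quotient
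\[
\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}
\]
equals $1$ on $B_r\times B_r$, is nonnegative on $B_{r_0/4}\times B_{r_0/4}$, and is $O(r)$
elsewhere. By \eqref{C1} and symmetrization,
$-\int\hw\nabla V\cdot X\ge\frac1{4\pi}\hw(B_r)^2-Cr$.

Let $\mathcal J=\int_M\dist(\cdot,x_0)^{1/2}|J|$. Since $|X|\le\sqrt{r|x|}$, testing
$\nabla\hw-\hw\nabla V$ by $X$ gives
\[
\frac1{4\pi}\hw(B_r)\big(\hw(B_r)-8\pi\big)\le r\int_{B_{r_0}\setminus B_r}\frac\hw{|x|}
+C\sqrt r\,(1+\mathcal J).
\]
The integral of the first term on the right with respect to $dr/r$ is at most $m$. We use this
inequality for $r<\min\{r_0/8,(2+\mathcal J)^{-2}\}$ and the total mass for larger $r$. As
geodesic and coordinate balls are comparable, we obtain $B_+\lesssim\ln(2+\mathcal J)$.

If $\calD=0$, then $J=0$. Otherwise $\io e^{|\nabla h|/\sqrt\calD}\lesssim1$ by \eqref{h} and
Trudinger's inequality, and
$w|\nabla h|\le\sqrt\calD\,\big(w\ln_+w+e^{|\nabla h|/\sqrt\calD}\big)$. Hence
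\[
\mathcal J\lesssim\sqrt\calD\,\Big(1+\int_MR^{1/2}w\ln_+w\Big)\lesssim\sqrt\calD\,(1+\calH).
\]
Thus $B_+\lesssim\ln(2+\calD)+\ln(2+\calH)$. Inserting this into \eqref{F2} proves the lemma.\qed

\end{document}
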